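\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{subsection}

\newcommand{\A}{\mathbf{A}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\disc}{\mathrm{disc}}
\newcommand{\cusp}{\mathrm{cusp}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
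\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}

\begin{document}

\title[The Sarnak--Xue conjecture]{The Sarnak--Xue conjecture for the discrete spectrum of isotropic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the multiplicity conjecture and the lattice point conjecture of Sarnak and Xue for the principal congruence subgroups of any simply connected, absolutely almost simple group over a number field. No compactness is assumed, and the multiplicities are those of the whole discrete spectrum. The results therefore apply to quasi-split unitary groups, to $\Sp_{2n}(\mathbf Z)$, and to all isotropic forms of the orthogonal and exceptional groups. We also obtain Sarnak's density estimate for cusp forms on these groups. The proof bounds the kernel of the trace formula one geometric conjugacy class at a time, unipotent and mixed classes included.
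\end{abstract}

\maketitle
\tableofcontents

\section{\textbf{Introduction}}

Mok \cite{M}, following Arthur \cite{A2}, decomposed the discrete automorphic spectrum of a quasi-split unitary group into packets indexed by cusp forms on general linear groups. A representation in this decomposition can fail to be tempered for two reasons. Its parameter may be non-trivial on Arthur's $\SL_2$, or one of the cusp forms may violate the Ramanujan conjecture. The second possibility is the reason that \cite{M} has to allow unbounded local parameters. The classification leaves open how large the non-tempered part of the spectrum is.

Sarnak and Xue \cite{SX} predicted an answer for every semisimple group. A representation whose matrix coefficients lie in $L^{p}$ for no $p<p(\pi)$ should occur at most $V^{2/p(\pi)+\epsilon}$ times on a principal congruence quotient of volume $V$. In this paper we prove the prediction for the quasi-split unitary groups and for all other simple groups over number fields. Both kinds of non-tempered representations are treated together, and neither the classification nor any bound towards the Ramanujan conjecture is used. Most of the work concerns isotropic groups, whose rational points need not be semisimple and whose discrete spectrum need not be cuspidal.

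\bigskip

\noindent The paper is arranged as follows.

Section two states the theorems and compares them with earlier results.

Section three is local. Every conjugacy class carries a canonical measure, and we bound the volumes of its bounded parts, uniformly in the class and in the place. The bound comes from a computation over the algebraic closure, which an inequality of integral geometry transfers to the rational points.

Section four turns these volumes into a bound for the contribution of one geometric class to the truncated kernel. A non-semisimple class usually contains infinitely many rational classes. We sum over them by counting torsors under the component group of the centralizer.

Section five counts the characteristic polynomials that can occur at a given level, separately for each type of centralizer. The count is sharp for several singular types, and it is carried out root system by root system.

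Section six combines these estimates, shows that square-integrable forms keep most of their mass at polynomial height in the cusps, and deduces the theorems.

\bigskip

The name \emph{Theorem} is kept for the results of section two, whose proofs end in section six. Intermediate results are called \emph{Propositions} or \emph{Lemmas}.

\section*{Notation}

We denote by $F$ a number field and by $\A$ its ring of adeles. For each place $v$ we fix an embedding $\overline F\hookrightarrow\overline F_v$, and extend the normalized absolute value $|\cdot|_v$ to $\overline F_v$. For finite $v$ we write $\oo_v$ for the ring of integers, $\kappa_v$ for the residue field, and $q_v=|\kappa_v|$. The norm of an ideal is written $\Nm\mathfrak a$.

The group $G$ is connected, simply connected and absolutely almost simple over $F$. It has dimension $d$, absolute rank $r$, and $\nu$ positive roots, and $G'$ is its adjoint group. Over a finite Galois extension $F_0$ of $F$ we identify $G$ with a Chevalley group. We use the usual notation $B=TN$, $\overline N$, $\Phi$, $W$, $w_0$, $\rho$, $u_\alpha$. The fundamental weights $\omega_i$ and coweights $\varpi_i^\vee$ are numbered as in Bourbaki, and $\chi_i$ is the character of highest weight $\omega_i$. The variety of semisimple classes is $\cc=G/\!/G$. For a Levi subgroup $M\supset T$ we write $\nu_M$ for its number of positive roots and $T_M$ for its connected centre.

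A family of constructible sets or of maps has \emph{bounded complexity} if its members are described by a bounded number of polynomials of bounded degree in a bounded number of variables. This property is preserved by projections and the other operations of elimination theory. Finite sets of bounded complexity have bounded cardinality.

Implied constants, and constants called $C$, may depend on $\epsilon>0$ and on the fixed data of section 2.1. They never depend on the level or on a conjugacy class. The value of $\epsilon$ may change from line to line.

\section{\textbf{Statement of the main theorems}}

\subsection{Congruence subgroups and norms}

Fix a finite set of places $S$, containing the archimedean ones, such that $G_S=\prod_{v\in S}G(F_v)$ is not compact. Fix also an embedding of $G$ in a general linear group. Let $\q$ be a non-zero ideal of the ring $\oo_S$ of $S$-integers, and put $q=\Nm\q$. For $v\notin S$ let $K_v$ be the group of integral matrices in $G(F_v)$ with integral inverse, and let $K_v(\q)$ be the subgroup of those congruent to $1$ modulo $\q$. Put
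\[
\Gamma(\q)=G(F)\cap\prod_{v\notin S}K_v(\q),\qquad V(\q)=[\Gamma(1):\Gamma(\q)].
\]
Strong approximation gives $V(\q)\asymp q^d$.

Let $v\in S$ and $g\in G(\overline F_v)$. For a dominant weight $\lambda$, let $\|g\|_{\lambda,v}$ be the largest absolute value of a matrix entry of $g$ in the representation of highest weight $\lambda$, in a fixed basis of weight vectors. Put
\[
\|g\|_v=\|g\|_{\rho,v},\qquad \|g\|=\prod_{v\in S}\|g_v\|_v\quad(g\in G_S).
\]
Then $\|g^{-1}\|_v\asymp\|g\|_v\gg1$. If the semisimple part of $g$ is conjugate to $t\in T$, let $H_v(g)$ be the dominant conjugate of $\log|t|_v$. Since eigenvalues are bounded by matrix entries,
\begin{equation}\label{eig}
e^{\langle\lambda,H_v(g)\rangle}\ll\|g\|_{\lambda,v}.
\end{equation}

Choose minimal parabolic subgroups $P_v$ of $G_{F_v}$ and maximal split tori in them. Let $A^-=\prod_{v\in S}A_v^-$ be the cone in these tori on which the roots of the $P_v$ have absolute value at most $1$. The two sides of \eqref{eig} are comparable on $A^-$, so that $\|a\|^{-2}\asymp\prod_v\delta_{P_v}(a)$ there. Let $U=U^{-1}$ be a compact neighbourhood of $1$ in $G_S$, bi-invariant under a good maximal compact subgroup, and so large that $G_S=UA^-U$. With $\Xi$ the spherical function of Harish-Chandra, we have the standard estimates
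\begin{equation}\label{cartan}
\vol(UaU)\asymp\|a\|^2,\qquad \Xi(g)\ll\|g\|^{-1+\epsilon}.
\end{equation}

\subsection{Statement of main results}

\begin{theorem}\label{count}
For all $\q$ and all $R\geq1$,
\[
\#\{\gamma\in\Gamma(\q):\|\gamma\|\leq R\}\ll (RV(\q))^\epsilon\Big(\frac{R^2}{V(\q)}+R\Big).
\]
\end{theorem}

The ball has volume $R^{2+o(1)}$, so the second term is the square root of the volume.

Let $\pi$ be an irreducible unitary representation of $G_S$. Write $p(\pi)\in[2,\infty]$ for the infimum of the $p\geq2$ such that its $K$-finite matrix coefficients lie in $L^p(G_S)$. Write $m_\disc(\pi,\q)$ and $m_\cusp(\pi,\q)$ for its multiplicities in the discrete and cuspidal parts of $L^2(\Gamma(\q)\backslash G_S)$.

\begin{theorem}\label{mult}
For every $\pi$ we have $m_\disc(\pi,\q)\ll_\pi V(\q)^{2/p(\pi)+\epsilon}$.
\end{theorem}

Call a set $\Omega$ of such representations \emph{bounded} if two conditions hold. The archimedean infinitesimal characters of its members are bounded, and at the finite places of $S$ its members have non-zero vectors fixed by one open subgroup.

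\begin{theorem}\label{density}
Let $\Omega$ be bounded and $2\leq p\leq\infty$. Then
\[
\sum_{\pi\in\Omega,\ p(\pi)\geq p}m_\cusp(\pi,\q)\ll_\Omega V(\q)^{2/p+\epsilon}.
\]
If only finitely many infinitesimal characters occur in $\Omega$, the same bound holds with $m_\disc$ in place of $m_\cusp$.
\end{theorem}

Theorem \ref{mult} is a special case of theorem \ref{density}. For the quasi-split group $\SU_{E/F}(N)$, theorem \ref{density} bounds the number of cusp forms that are non-tempered by a given amount at a given place, whatever their global parameter may be. Here is another example.

\begin{corollary}
Let $n\geq2$. The number of $\gamma\in\Sp_{2n}(\mathbf Z)$ with $\gamma\equiv1\pmod q$ and with entries bounded by $X\geq1$ is
\[
\ll (qX)^\epsilon\big(X^{n(n+1)}q^{-n(2n+1)}+X^{n(n+1)/2}\big).
\]
As $q\to\infty$, all but a proportion $o(1)$ of the elements of $\Sp_{2n}(\mathbf Z/q\mathbf Z)$ have a lift with entries at most $q^{(2n+1)/(n+1)+\epsilon}$.
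\end{corollary}

\begin{proof}
The matrices in question have $\|\gamma\|\ll X^{n(n+1)/2}$, so theorem \ref{count} gives the first assertion. In the range $R\leq V(\q)$ that theorem is the weak injective radius property of Golubev and Kamber. They show \cite{GK} that this property and a spectral gap imply optimal lifting, and the gap is provided here by property (T).
\end{proof}

\begin{rem}
We do not treat non-principal congruence subgroups, and we do not bound residual representations uniformly in a varying infinitesimal character. The constants are ineffective, because the Brauer--Siegel theorem is used.
\end{rem}

\subsection{Review of earlier results}

Sarnak and Xue \cite{SX} formulated the multiplicity and counting conjectures. They proved them for cocompact arithmetic lattices in $\SL_2(\mathbf R)$ and $\SL_2(\mathbf C)$, and obtained a weaker exponent for $\SU(2,1)$. Their argument for $\SL_2$ first counts the traces, which are constrained modulo $q^2$, and then the elements of given trace. Our proof keeps this division. Non-compact quotients of rank one were studied in \cite{HK}, and products of groups $\SL_2$ in \cite{FHMM,Ke}. Golubev and Kamber \cite{GK} clarified the relations between counting, density and lifting, and asked for spectral consequences in the non-uniform case. For recent work on spherical density for real groups see \cite{Lu}.

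In higher rank the Kuznetsov formula has given a spherical density theorem and the counting bound in norm balls for $\SL_n(\mathbf Z)$. This is the work of Assing--Blomer \cite{AB}, Jana--Kamber \cite{JK} and Assing--Blomer--Nelson \cite{ABN}, and it transfers to certain division algebras. There non-temperedness is measured by the largest real part of a Langlands parameter, and for cusp forms \cite{ABN} obtains a saving beyond the conjecture, which we do not recover. For $\Sp_4$ see \cite{As}.

The endoscopic classification has been applied to cohomological representations, under restrictions on the level. This was done for unitary groups by Marshall--Shin \cite{MS} and Dalal--Gerbelli-Gauthier \cite{DG}, often with sharper exponents, and for $\mathrm{SO}_5$ by Evra--Gerbelli-Gauthier--Gustafsson \cite{EGG}. For the present status of the classification see \cite{AGIKMS,HD}.

Uniform bounds for semisimple orbital integrals, with a loss of a power of $q_v$, are due to Shin--Templier, with appendices by Kottwitz and by Cluckers--Gordon--Halupczok \cite{ST}. We cannot afford this loss, and we need all classes, so section three gives a different argument.

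\section{\textbf{Volumes of conjugacy classes}}

\subsection{The canonical measure}

By a \emph{class} we mean a geometric conjugacy class $\cO\subset G$ that contains a point of $G(F)$. We write $\dim\cO=2m$. A tangent vector $\dot\gamma$ at $\gamma\in\cO$ corresponds to the element $X\in\g/\g_\gamma$ with $\dot\gamma\gamma^{-1}=(1-\Ad\gamma)X$. Using the Killing form, put $\beta(X,Y)=\langle(1-\Ad\gamma)X,Y\rangle$. This is a non-degenerate bilinear form on $\g/\g_\gamma$, and
\begin{equation}\label{beta}
\beta(X,Y)=\langle\dot\gamma\gamma^{-1},Y\rangle,\qquad \beta(Y,X)=-\langle\gamma^{-1}\dot\gamma,Y\rangle .
\end{equation}
Its determinant is an invariant section, defined over $F$, of the square of the canonical bundle. We give $\cO(F_v)$ the measure $\mu_v=|\det\beta|_v^{1/2}$.

\begin{lemma}\label{lagr}
The variety of Borel subgroups containing $\gamma\in\cO$ has dimension $\nu-m$, and $\cO\cap B$ has dimension $m$. At a general point of a component of $\cO\cap B$, the form $\beta$ vanishes on the tangent space of that component.
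\end{lemma}

\begin{proof}
The first assertion is Steinberg's \cite{St2}. The second follows by counting pairs formed by an element and a Borel subgroup.

A component of $\cO\cap B$ lies in a coset $tN$. It is the $N$-saturation of $t\exp\mathcal V$, where $\mathcal V$ is a component of the intersection of $\n=\mathrm{Lie}\,N$ with a nilpotent orbit of $\g_t$. By \eqref{beta}, the elements of $\n$ are orthogonal on both sides to all vectors tangent to $\cO\cap tN$. It remains to consider $X,Y\in\g_t$ that are tangent to $\mathcal V$ at a general point $Z$. We have
\[
\beta(X,Y)=-\langle[Z,\phi(\ad Z)X],Y\rangle,\qquad \phi(z)=(e^z-1)/z.
\]
The space of such $X$ is isotropic for the form $\langle[Z,X],Y\rangle$, by \cite[Theorem 3.3.7]{CG}. It is stable under $\ad Z$, because $\exp(\tau Z)$ fixes $Z$ and preserves $\mathcal V$. Hence $\beta(X,Y)=0$.
\end{proof}

\subsection{An inequality of integral geometry}

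The next lemma is in the spirit of Crofton's formula and of its $p$-adic analogue \cite{O}.

\begin{lemma}\label{crofton}
Let $k'/F_v$ be an extension of bounded degree, let $Z\to\cO_{k'}$ be \'etale, and let $u_1,\dots,u_{2m}$ be regular functions on $Z$, all of bounded complexity. Let $Z^\natural\subset Z(k')$ be the set of points lying over $\cO(F_v)$. Then, uniformly in $v$,
\[
\int_{\{z\in Z^\natural:\ |u_i(z)|_v\leq R_i\}}|du_1\wedge\dots\wedge du_{2m}|_v\ll R_1\cdots R_{2m}.
\]
\end{lemma}

\begin{proof}
By restriction of scalars, $Z^\natural$ is the set of $F_v$-points of a variety of bounded complexity that is \'etale over $\cO$. Choose a basis $(e_l)$ of $k'$ over $F_v$ with $|\sum c_le_l|_v\geq\max_l|c_le_l|_v$ for all $c_l\in F_v$, and write $u_i=\sum_lu_{il}e_l$. The $u_{il}$ are regular functions on that variety, and $|u_{il}|_v\leq R_i/|e_l|_v$ on the domain of integration.

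Expanding the form gives a bounded number of terms $\prod_ie_{l_i}\bigwedge_idu_{il_i}$. A point where such a term is non-zero is isolated in its fibre under the map $(u_{il_i})_i$ to $F_v^{2m}$. The number of isolated points in a fibre is bounded. By change of variables the term therefore contributes $\ll\prod_i|e_{l_i}|_v\cdot\prod_iR_i/|e_{l_i}|_v$.
\end{proof}

\subsection{Coordinates on the unipotent radical}

Let $v\in S$, and let $\mathbf v_-$ be a lowest weight vector in the representation of highest weight $\rho$. For $y\in\overline F_v$ put $\hat y=1$ if $|y|_v\leq1$, and $\hat y=y$ otherwise. The following is the rank one reduction of Gindikin and Karpelevich, written in Bott--Samelson coordinates.

\begin{lemma}\label{gk}
There are finitely many systems $(y_1,\dots,y_\nu)$ of rational functions on $N$ with the following property. For every $n\in N(\overline F_v)$ one of the systems is regular at $n$, and with $Z=\|n\mathbf v_-\|_v$ it satisfies $|y_j(n)|_v\ll Z$ and
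\[
\big|\textstyle\bigwedge^m(dn\,n^{-1})\big|_v\ll Z\max_{|J|=m}\Big|\bigwedge_{j\in J}\dfrac{dy_j}{\hat y_j}\Big|_v
\]
on any $m$ tangent vectors at $n$.
\end{lemma}

\begin{proof}
Let $w_0=s_1\cdots s_\nu$ be a reduced word, with simple roots $\alpha_j$. Put $k_j(y)=u_{\alpha_j}(y)\dot s_j$ if $|y|_v\leq1$, and $k_j(y)=u_{-\alpha_j}(1/y)$ otherwise. These elements are bounded, and $u_{\alpha_j}(y)\dot s_j\in k_j(y)\alpha_j^\vee(\hat y)N$.

Write $n\dot w_0=\prod_ju_{\alpha_j}(z_j)\dot s_j$, so that the invariant volume form is $\bigwedge dz_j$. By induction, the product of the first $j$ factors lies in $k_1(y_1)\cdots k_j(y_j)t_jN$, where $t_0=1$ and
\[
y_j=\alpha_j(t_{j-1})z_j+\phi_j(z_1,\dots,z_{j-1}),\qquad t_j=\alpha_j^\vee(\hat y_j)\,s_j(t_{j-1}).
\]
Once we specify which $y_j$ have absolute value at most $1$, these are rational functions of $n$. We have $\rho(t_j)=\hat y_j\,\rho(t_{j-1})\,\alpha_j(t_{j-1})^{-1}$, and hence
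\[
\bigwedge_jdz_j=\rho(t_\nu)\bigwedge_j\frac{dy_j}{\hat y_j}.
\]
Moreover $|\rho(t_\nu)|_v\asymp Z$. The exponent of $\hat y_j$ in $\rho(t_\nu)$ is the height of the positive coroot $s_\nu\cdots s_{j+1}\alpha_j^\vee$, so $|y_j|_v\ll Z$.

Write $dn\,n^{-1}=\mathsf M\cdot(dy_j/\hat y_j)_j$. We have shown that $|\det\mathsf M|_v\asymp Z$, and we claim that $\mathsf M^{-1}$ is bounded. A bounded element $X$ of $\mathrm{Lie}\,B$, acting on the left, moves $k_1(y_1)B$ along a vector field $(c+c'y_1)\partial/\partial y_1$ with bounded coefficients. Thus $|\dot y_1|_v\ll|\hat y_1|_v$, the derivative $\dot k_1$ is bounded, and $Xk_1=\dot k_1+k_1X_1$ with $X_1\in\mathrm{Lie}\,B$ bounded. Repeating this with $X_1$ and $k_2$, and so on, proves the claim. Every minor of $\mathsf M$ is $\pm\det\mathsf M$ times a minor of $\mathsf M^{-1}$, and the lemma follows.
\end{proof}

\subsection{The volume bounds}

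\begin{proposition}\label{volume}
The following bounds hold uniformly in $\cO$, $\q$ and $v$.

\noindent (a) If $v\notin S$, then $\mu_v(\cO(F_v)\cap K_v(\q))\ll|\q|_v^m$.

\noindent (b) If $v\in S$ and $R\geq1$, then $\mu_v\{\gamma\in\cO(F_v):\|\gamma\|_v\leq R\}\ll R^{1+\epsilon}$.
\end{proposition}

\begin{proof}
Fix a linear section $Y$ of dimension $m$ of the projective variety $G/B$. By lemma \ref{lagr}, every $\gamma\in\cO$ lies in a Borel subgroup that belongs to $Y$. Every point of $(G/B)(\overline F_v)$ has the form $\dot w\bar nB$ with $\bar n\in\overline N$ bounded, and with $\bar n$ integral if $v$ is finite. So every $\gamma$ has a preimage with bounded $\bar n$ under one of the maps
\[
\{\bar n:\dot w\bar nB\in Y\}\times(\cO\cap B)\longrightarrow\cO,\qquad(\bar n,b)\mapsto\dot w\bar n\,b\,\bar n^{-1}\dot w^{-1}.
\]
The source has dimension at most $2m$. After we discard a subset of $\cO$ of smaller dimension, these maps are \'etale and lemma \ref{lagr} applies at every preimage. They have bounded complexity. Hence the preimages of $F_v$-points are rational over the compositum $k'$ of all extensions of $F_v$ of some bounded degree, and $[k':F_v]$ is bounded independently of $v$.

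Choose bases of the tangent spaces of the two factors at $(\bar n,b)$. The first gives vectors $X_j=\bar n^{-1}\dot{\bar n}_j$ and the second gives vectors $\dot b_i$. By lemma \ref{lagr} and \eqref{beta},
\[
\det\beta=\pm\det\langle\dot b_ib^{-1},X_j\rangle\cdot\det\langle b^{-1}\dot b_i,X_j\rangle .
\]
Write $b=nt$ and $b^{-1}=n't^{-1}$. The element $t$ is locally constant, so $\dot bb^{-1}=\dot nn^{-1}$ and $b^{-1}\dot b=-\dot n'n'^{-1}$. By the Cauchy--Binet formula,
\begin{equation}\label{cb}
|\det\beta|_v^{1/2}\ll\max_{|I|=m}|d\bar n_I|_v\cdot\big|\textstyle\bigwedge^m(dn\,n^{-1})\big|_v^{1/2}\,\big|\bigwedge^m(dn'\,n'^{-1})\big|_v^{1/2}.
\end{equation}
Here $d\bar n_I$ is the product of the differentials of $m$ root coordinates of $\bar n$. The constant is $1$ for almost all $v$.

In case (a) the root coordinates of $n$ and $n'$ are $\ll|\q|_v$, again with constant $1$ for almost all $v$. The right side of \eqref{cb} is bounded by the largest of the forms $|d\bar n_I\wedge dn_J|_v$ and $|d\bar n_I\wedge dn'_J|_v$. Lemma \ref{crofton} gives the result.

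In case (b) we have $\|b^{\pm1}\|_v\ll R$. Applying $b$ and $b^{-1}$ to $\mathbf v_-$ gives
\[
\|n\mathbf v_-\|_v\ll R\,|\rho(t)|_v,\qquad\|n'\mathbf v_-\|_v\ll R\,|\rho(t)|_v^{-1},
\]
and both bounds are $\ll R^2$. By lemma \ref{gk}, the right side of \eqref{cb} is $\ll R\max|d\bar n_I\wedge\bigwedge_Jdy_j/\hat y_j|_v$, where the $y_j$ are coordinates of $n$ or of $n'$ and $|y_j|_v\ll R^2$. Divide the range of each $|\hat y_j|_v$ into dyadic intervals. By lemma \ref{crofton}, each of the $O(R^\epsilon)$ pieces contributes $O(R)$.
\end{proof}

\subsection{Good places}\label{goodplaces}

Suppose that $\cO$ meets $\Gamma(\q)$, and let $t\in T(\overline F)$ be conjugate to the semisimple parts of its elements. Let $D\in\oo_S$ be the product of the numbers $1-\lambda$, where $\lambda$ runs over the distinct eigenvalues $\lambda\neq1$ of $\Ad t$. A place $v\notin S$ is \emph{good} if it does not divide $\q D$ and lies outside a sufficiently large finite set that depends only on the fixed data. Let $\mathfrak b$ be the product of the other places $v\notin S$.

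For good $v$ let $\cO_v^\circ$ be the set of $\gamma\in\cO(F_v)\cap K_v$ such that $\Ad\gamma-1$ still has rank $2m$ modulo $v$.

\begin{lemma}\label{good}
Let $v$ be good.

\noindent (a) The complement of $\cO_v^\circ$ in $\cO(F_v)\cap K_v$ has measure $O(q_v^{-1})$.

\noindent (b) Any two points of $\cO_v^\circ$ are conjugate over the maximal unramified extension of $F_v$. If $I\subset G'$ is the centralizer of one of them, then $\pi_0(I)$ and $X^*(I^\circ)$ are unramified. The points of $(G'/I^\circ)(F_v)$ above $\cO_v^\circ$ have measure at most $L_v(1,X^*(I^\circ))(1+O(q_v^{-2}))$.
\end{lemma}

\begin{proof}
Let $\gamma=su\in\cO(F_v)\cap K_v$. Since $v\nmid D$, the absolutely semisimple part of $\gamma$ in its topological Jordan decomposition has the same centralizer $M$ as $s$. Thus $M$ is a reductive subgroup scheme over $\oo_v$, and its bounded central element $s$ lies in $K_v$. By \cite[Proposition 7.1]{K1} the elements $s$ that arise form one $K_v$-orbit, which has measure $O(1)$. The measure $\mu_v$ is the product of the canonical measures of the class of $s$ in $G$ and of the class of $u=\exp X$ in $M$. On the latter class, $\beta$ differs from the Kirillov--Kostant form by a unipotent operator and a sign.

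Let $\m=\bigoplus\m_i$ be the Jacobson--Morozov grading attached to this class, and $P\subset M$ the corresponding parabolic subgroup. We can take both to be defined over $\oo_v$. By Ranga Rao's formula \cite{R}, the measure on the integral points of the class is the image under conjugation of
\[
dk\cdot|\det(\ad X:\m_{-1}\to\m_1)|_v^{1/2}\,dX\qquad\text{on }M(\oo_v)\times\m_{\geq2}(\oo_v),
\]
where $dk$ has total mass $|(M/P)(\kappa_v)|\,q_v^{-\dim M/P}\ll1$. The point lies in $\cO_v^\circ$ exactly when the reduction of $X$ lies in the open $P$-orbit. This proves (a).

It also shows that every point of $\cO_v^\circ$ is integrally conjugate, over the maximal unramified extension, to $t\exp X_0$ with $X_0$ in a fixed finite list. The centralizer of $t\exp X_0$ is that of $X_0$ in one of finitely many reductive subgroups. Outside finitely many residue characteristics it is smooth, has finite \'etale component group, and its identity component is an extension of a reductive group scheme by a split unipotent one. By Lang's theorem, the measure in (b) is at most $|G'(\kappa_v)|\,|I^\circ(\kappa_v)|^{-1}q_v^{-2m}$. The formula for the order of a finite reductive group completes the proof.
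\end{proof}

\section{\textbf{The contribution of a single class}}

From now on $q$ is larger than a suitable constant. This is harmless. For bounded $q$, theorem \ref{count} follows from the volume of the ball, and in theorem \ref{density} we may replace $\q$ by a multiple.\subsection{Centralizers}\label{centralizers}

Let $\gamma\in\Gamma(\q)$ have semisimple part conjugate to $t\in T(\overline F)$. The eigenvalues of $\gamma$ are congruent to $1$ modulo $\q$, so
\begin{equation}\label{cong}
\lambda(t)\equiv1\pmod\q\qquad\text{for all }\lambda\in X^*(T).
\end{equation}
As $q$ is large, no $\lambda(t)$ is a non-trivial root of unity of bounded order. Hence $\lambda(t)=1$ whenever $\lambda$ is a rational combination of roots that are trivial on $t$. So the centralizer of $t$ is a Levi subgroup $M$, and $t\in T_M$. We call $M$ the \emph{type} of $t$. For the same reason $t$ is not conjugate to $zt$ for any central $z\neq1$, so its centralizer in $G'$ is also a Levi subgroup.

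A Levi subgroup of $G'$ has connected centre and at most one simple factor $M_1$ that is not of type $A$. The component group $\cA$ of the centralizer of $\gamma$ in $G'$ is therefore that of a unipotent element of the adjoint group of $M_1$. By the classification of these groups \cite[Chapters 6 and 8]{CoM}, one of the following holds.
\begin{enumerate}
\item[(I)] $\cA$ is an elementary abelian $2$-group. Galois acts on it through the outer automorphisms of $M_1$, and $|\cA|\leq2$ if $M_1$ is of type $D_4$. So $\cA$ is a successive extension of trivial modules $\mathbf Z/2\mathbf Z$.
\item[(II)] $\cA\cong S_3$. Either $M=G$, or $G$ is of type $E_7$ or $E_8$ and $M_1$ is of type $E_6$ or $E_7$.
\item[(III)] $\cA\cong S_4$ or $S_5$, and $\gamma$ lies in the unipotent class $F_4(a_3)$ or $E_8(a_7)$.
\end{enumerate}

\subsection{The truncated integral}

Fix $\theta\geq1$; constants may now depend on it. Let $\cX_\theta$ be the image in $\Gamma(1)\backslash G_S$ of $\{x:\|x\|\leq q^\theta\}$. Let $f$ be the characteristic function of $\{g\in G_S:\|g_v\|_v\leq R_v\}$, where $R_v\geq1$ and $R=\prod_vR_v\ll q^d$. Put
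\[
J(\cO)=\int_{\cX_\theta}\ \sum_{\gamma\in\Gamma(\q)\cap\cO}f(x^{-1}\gamma x)\,dx .
\]

\begin{proposition}\label{oneclass}
In the cases (I), (II) and (III) we have respectively
\[
J(\cO)\ll Rq^{-m+\epsilon},\qquad J(\cO)\ll Rq^{-m+\epsilon}\,\Nm\mathfrak b,\qquad J(\cO)\ll Rq^\epsilon .
\]
\end{proposition}

The proof occupies the rest of the section. Extend $f$ to $G(\A)$ by the characteristic functions of the groups $K_v(\q)$. Fix a compact open subgroup $K'\subset G'(\A^S)$ that contains the image of $\prod K_v$ and normalizes all the $K_v(\q)$. Let $\cX'\subset G'(\A)$ be the set of products $x_Sk$ with $x_S\in G_S$, $\|x_S\|\leq q^\theta$ and $k\in K'$. The map $\Gamma(1)\backslash G_S\to G'(F)\backslash G'(\A)/K'$ is open and has bounded fibres, so we may integrate over the image of $\cX'$ instead.

A base point in $\cO(F)$, with centralizer $I_0$, gives an $\cA$-torsor $G'/I_0^\circ\to\cO$. For $\xi\in H^1(F,\cA)$ let $\cO_\xi\to\cO$ be its twist, to which we pull back $f$ and the $\mu_v$. Every point of $\cO(F)$ lifts to some $\cO_\xi(F)$. Thus
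\[
J(\cO)\ll\sum_\xi J_\xi,\qquad J_\xi=\int_{G'(F)\backslash G'(F)\cX'}\ \sum_{z\in\cO_\xi(F)}f(x^{-1}z)\,dx .
\]
The stabilizers of the points of $\cO_\xi$ are connected and have a common character module $X_\xi$. Let $\mathfrak r(\xi)$ be the product of the good places $v$ for which no point of $\cO_\xi(F_v)$ lies above $\cO_v^\circ$.

\begin{lemma}\label{Jxi}
We have $J_\xi=0$ unless $\Nm\mathfrak b$ and $\Nm\mathfrak r(\xi)$ are at most $q^C$. In that case $J_\xi\ll Rq^{-m+\epsilon}/\Nm\mathfrak r(\xi)$.
\end{lemma}

\begin{proof}
Suppose that $f(x^{-1}\gamma x)\neq0$ with $\gamma\in\cO(F)$ and $x\in\cX'$. Then $\gamma$ has height at most $q^C$. The same is then true of $D$ and of a non-zero minor of order $2m$ of $\Ad\gamma-1$. This proves the first assertion. It also allows us to replace $K_v$ by $\cO_v^\circ$ in the definition of $f$ whenever $q_v>q^C$.

The rational orbit of a point $z$ with stabilizer $I$ contributes
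\begin{equation}\label{unfold}
\int_{I(\A)\backslash G'(\A)}f(g^{-1}z)\,\vol\{h\in I(F)\backslash I(\A):hg\in G'(F)\cX'\}\,dg,
\end{equation}
where we use Tamagawa measures. We claim that the inner volume is $\ll\tau(I)q^\epsilon$ whenever $f(g^{-1}z)\neq0$.

Since $G'/I$ is quasi-affine, every character of $I$ occurs on a vector in some representation of $G'$ \cite{BHM}. There are finitely many possibilities for $I$ up to geometric conjugacy. So we can fix one representation $\mathsf W$ in which generators $\psi$ of $X^*(I)$ always occur. Let $\mathsf W_\psi$ be the eigenspace, and let $\omega$ span its top exterior power; these are defined over an extension of bounded degree. Suppose that $hg=\delta x$ with $\delta\in G'(F)$ and $x\in\cX'$. The image of $\delta^{-1}z$ in $\cO(F)$ has height $q^{O(1)}$. Hence so has the Lie algebra of its centralizer, and so has the joint eigenspace $\delta^{-1}\mathsf W_\psi$ of that algebra. With adelic norms,
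\[
|\psi(h)|^{-\dim\mathsf W_\psi}\,\|g^{-1}\omega\|=\|x^{-1}\delta^{-1}\omega\|\in[q^{-C},q^C].
\]
So $\log|\psi(h)|$ lies in an interval of length $O(\log q)$. The norms to $F$ of the $\psi$ span a subgroup of finite index in the group of rational characters of $I$, and the claim follows.

An adelic orbit contains at most $|\ker^1(F,I)|$ rational orbits. By Sansuc's formula \cite{Sa} and Weil's conjecture on Tamagawa numbers \cite{K2,Ch},
\[
\tau(I)\,|\ker^1(F,I)|=|\mathrm{Pic}\,I| .
\]
This is bounded, since $I$ has finitely many geometric types and a lattice of bounded rank admits finitely many finite group actions. On $\cO_\xi$ the section $\det\beta$ is a rational multiple of the square of an invariant gauge form. By the product formula, the quotient measure in \eqref{unfold} is therefore a bounded multiple of
\[
L^*(1,X_\xi)\prod_vL_v(1,X_\xi)^{-1}\mu_v,
\]
where $L^*$ is the leading coefficient of the Artin $L$-function and $L_v=1$ for archimedean $v$. Summing over the orbits gives
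\[
J_\xi\ll q^\epsilon L^*(1,X_\xi)\prod_vL_v(1,X_\xi)^{-1}\int_{\cO_\xi(F_v)}f_v\,d\mu_v .
\]

The splitting field of $X_\xi$ has bounded degree, and by lemma \ref{good} it is unramified outside $S$ and $\mathfrak b\,\mathfrak r(\xi)$. Artin induction and the Brauer--Siegel theorem give $L^*(1,X_\xi)\ll q^\epsilon$. By proposition \ref{volume} and lemma \ref{good}, the local factors have the following bounds:
\begin{itemize}
\item $O(R_v^{1+\epsilon})$ for $v\in S$;
\item $O(|\q|_v^m)$ for $v\mid\mathfrak b$, and $O(q_v^{-1})$ for $v\mid\mathfrak r(\xi)$;
\item $1+O(q_v^{-1})$ at the other places with $q_v\leq q^C$;
\item $1+O(q_v^{-2})$ at the remaining places.
\end{itemize}
The constants at the divisors of $\mathfrak b\,\mathfrak r(\xi)$ multiply to $O(q^\epsilon)$, and so do the factors of the last two kinds.
\end{proof}

\subsection{Summation over the torsors}

Consider case (I). By lemma \ref{good}(b), two classes $\xi$ with the same $\mathfrak r(\xi)=\mathfrak r$ differ by a class that is unramified outside $S$ and $\mathfrak b\,\mathfrak r$. By Kummer theory for $\mathbf Z/2\mathbf Z$ there are $O(q^\epsilon)$ such classes. Summing lemma \ref{Jxi} over the ideals with $\Nm\mathfrak r\leq q^C$ gives the proposition.

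Consider case (II). Since $S_3=\mathrm{Aut}(S_3)$, the class $\xi$ is determined by the corresponding form of $S_3$, that is, by a cubic \'etale algebra. By lemma \ref{good}(b) this algebra is unramified outside $S$ and $\mathfrak b\,\mathfrak r(\xi)$.

There are $O(X^{1+\epsilon})$ cubic algebras for which the product of the ramified primes has norm at most $X$. Indeed, by class field theory at most $O(X^\epsilon|\mathrm{Cl}(E)[3]|)$ of them have given ramification and given quadratic resolvent $E$, and $|\mathrm{Cl}(E)[3]|$ is bounded on average when $E$ is ordered by its discriminant \cite{DW}. Dividing the range of $\Nm\mathfrak r(\xi)$ dyadically, we get $\sum_\xi\Nm\mathfrak r(\xi)^{-1}\ll q^\epsilon\,\Nm\mathfrak b$, as required.

\subsection{The classes $F_4(a_3)$ and $E_8(a_7)$}

In case (III) we compare $f$ with a fixed test function. Here $G=G'$, and $\cO$ is a distinguished unipotent class. Its Jacobson--Morozov parabolic subgroup $P=LN_P$ is maximal and defined over $F$, and each element of $\cO$ lies in exactly one conjugate of $N_P$. An element of $N_P$ lies in $\cO$ exactly when its component in $\g_2$ is not a zero of the relative invariant $\Delta$ of the pair $(L,\g_2)$. The stabilizer in $L$ of such a component is finite.

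For $x=pk\in G(\A)$ put $\delta(x)=\delta_P(p)$, and define
\[
Z(f)=\int_{P(F)\backslash G(\A)}\delta(x)^{-\epsilon}\sum_{u\in(\cO\cap N_P)(F)}f(x^{-1}ux)\,dx .
\]
We have $\delta\leq q^C$ on $G(F)\cX'$, so $J(\cO)\ll q^{C\epsilon}Z(f)$.

Let $f_0$ be the characteristic function of $U\times\prod_{v\notin S}K_v$. Unfold $Z$ according to the $P(F)$-orbits of $u$. The factor of each term at a place $v\in S$ is a multiple, independent of the test function, of
\[
\int|\Delta(\gamma)|_v^{c\epsilon}f_v(\gamma)\,d\mu_v(\gamma).
\]
The integral is over the $G(F_v)$-orbit of $u$, the constant $c$ is positive, and $\Delta(\gamma)$ is computed after conjugating $\gamma$ into $N_P$ by the maximal compact subgroup. By proposition \ref{volume}(b) this integral is $\ll R_v^{1+C\epsilon}$. For $f_0$ it is $\gg1$, since there are finitely many local orbits and each has $1$ in its closure. Away from $S$ we have $f\leq f_0$. Therefore $Z(f)\ll R^{1+C\epsilon}Z(f_0)$, and it remains to see that $Z(f_0)$ is finite.

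Suppose that $f_0(x^{-1}ux)\neq0$. Modulo $P(F)$ we may write $x=nay$, with $n\in N_P(\A)$ and $y$ bounded, and with $a$ in the real split torus of a Siegel set of $L$. Every weight $\lambda$ that occurs in the $\g_2$-component of $u$ then satisfies $\lambda(a)\gg1$. This component is a stable vector for the derived group of $L$, since it has finite stabilizer and its orbit is closed. The Hilbert--Mumford criterion gives $\delta(x)\gg1$ and $\|\log a\|\ll1+|\log\delta(x)|$.

Now the integral of $\sum_\gamma f_0(x^{-1}\gamma x)$ over the part of $G(F)\backslash G(\A)$ of logarithmic height at most $j$ grows at most polynomially in $j$. This follows from Arthur's analysis of the truncated kernel \cite{A1}; see also \cite{FL}. Dividing the range of $\log\delta(x)$ into unit intervals, we get $Z(f_0)\ll\sum_{j\geq1}e^{-\epsilon j}j^C<\infty$. This completes the proof of proposition \ref{oneclass}.

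\section{\textbf{The number of semisimple classes}}

\subsection{Triangular systems}\label{triangular}

For $v\in S$ let $H_v$ be a dominant real coweight. Assume that
\[
-w_0H_v=H_v,\qquad\sum_{v\in S}\langle\rho,H_v\rangle\leq d\log q+O(1).
\]
Let $\cC$ be the set of points of $\cc(F)$ whose preimages $t\in T(\overline F)$ are integral outside $S$, satisfy \eqref{cong}, and satisfy $\langle\omega_i,H_v(t)\rangle\leq\langle\omega_i,H_v\rangle+O(1)$ for all $i$ and all $v\in S$.

\begin{proposition}\label{classes}
The number of points of $\cC$ of type $M$ is $O(q^{\nu-\nu_M+\epsilon})$.
\end{proposition}

The proof occupies this section. We may suppose that $M\neq G$, and we write $j$ for the semisimple rank of $M$. Put $x_i=\sum_v\langle\omega_i,H_v\rangle/\log q$. After enlarging the $H_v$, or changing them by a bounded amount, we may assume that $\sum x_i=d$.

Let $b_1,\dots,b_r\in F[\cc]$ separate the points of $\cc$. We say that they form a \emph{triangular system} with \emph{orders} $e_i$ and \emph{sizes} $\ell_i$ if the following two conditions hold.
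\begin{enumerate}
\item The difference between $b_i$ and some polynomial in $b_1,\dots,b_{i-1}$ vanishes to order $e_i$ at $1\in T$.
\item On the points of $\cC$ with given values of $b_1,\dots,b_{i-1}$, the function $b_i$ varies at each $v\in S$ in a disc of radius $O(X_{i,v})$, where $\prod_vX_{i,v}=q^{\ell_i}$.
\end{enumerate}
By (1) and \eqref{cong}, the earlier coordinates determine $b_i$ modulo $\q^{e_i}$, up to a fixed denominator. An adelic box of volume $X$ contains $O(1+X)$ points of $F$. So once the earlier coordinates are given, $b_i$ takes $O(1+q^{\ell_i-e_i})$ values. We call $\ell_i-e_i$ the \emph{excess} of $b_i$.

\begin{lemma}\label{sz}
Let $X\subset F^r$. Suppose that the $i$-th coordinate takes at most $B_i\geq1$ values on the points of $X$ with given earlier coordinates. Let $Y$ be a constructible subset of affine $r$-space, of bounded complexity and of codimension at least $j$. Then $|X\cap Y|\ll\prod_{i\notin J}B_i$ for some set $J$ of $j$ indices. If $j\geq1$ and the projection of $Y$ along the last coordinate has finite fibres, we can take $r\in J$.
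\end{lemma}

\begin{proof}
Project along the last coordinate. The image has codimension at least $j-1$, the points with infinite fibre form a set of codimension at least $j$, and the other fibres have bounded cardinality. Now use induction on $r$.
\end{proof}

In all our systems $\sum\ell_i=d$ and $\sum e_i=d-\nu$, so the excesses add up to $\nu$. The points of type $M$ lie in the image of $T_M$, which has codimension $j$. Thus the proposition holds as soon as
\begin{equation}\label{crit}
\text{all excesses are $\geq0$, and any $j$ of them add up to at least $\nu_M$.}
\end{equation}
If instead $\sum x_i=d+\sigma$ with $\sigma\geq0$, then scaling the sizes shows that the same system gives the bound $O(q^{\nu-\nu_M+\sigma})$. We shall need this for type $B$.

\begin{lemma}\label{major}
Let $e_1<\dots<e_n$ be an arithmetic progression, let $\ell_1\leq\dots\leq\ell_n$, and let $\kappa\in\mathbf R$. Suppose that $\sum_{i\leq k}\ell_i\geq\sum_{i\leq k}(2e_i-\kappa)$ for every $k$. Then for every set $J$ of $j$ indices,
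\[
\sum_{i\in J}(\ell_i-e_i)\geq\sum_{i\leq j}(e_i-\kappa).
\]
\end{lemma}

\begin{proof}
After an affine change of variables, $e_i=i$ and $\kappa=0$. Let $g$ be the least concave majorant of the function $k\mapsto|J\cap[1,k]|$ on $\{0,\dots,n\}$. Partial summation, used once with the monotonicity of $\ell$ and once with the hypothesis, gives
\[
\sum_{i\in J}\ell_i\geq\sum_i\ell_i\,(g(i)-g(i-1))\geq\sum_i2i\,(g(i)-g(i-1)).
\]
A maximal interval $(a,b]$ on which $g$ is linear, containing $c$ elements of $J$, contributes $c(a+b+1)$ to the last sum. These $c$ elements add up to at most $cb-c(c-1)/2$. Their ranks in $J$ add up to at most $ca+c(c+1)/2$. The two bounds total $c(a+b+1)$.
\end{proof}

\subsection{Type $A_{n-1}$}

Let $P(z)=\prod(z-\lambda_i)$ be the characteristic polynomial of $t\in\SL_n$. Write $P=\sum_{l=0}^nc_l\phi_l$, where
\[
\phi_{2i}=z^i(z-1)^{n-2i},\qquad\phi_{2i+1}=z^i(z+1)(z-1)^{n-2i-1}.
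\]
Comparing the extreme coefficients shows that $c_0=1$, that $c_1=0$, and that $c_l$ is an affine combination of the $\chi_i$ and $\chi_{n-i}$ with $i\leq l/2$. Comparing orders of vanishing at $z=1$ shows that $c_l$ vanishes to order $l$ at $t=1$. The outer automorphism multiplies $c_l$ by $(-1)^l$, so a constant multiple $b_{l-1}$ of $c_l$ is defined over $F$.

Since $H_v$ is dominant and symmetric, $\langle\omega_i,H_v\rangle$ is symmetric and concave in $i$. Hence the $b_i$ form a triangular system with $e_i=i+1$ and $\ell_i=x_{\lceil i/2\rceil}$. The $\ell_i$ increase and the quotients $\ell_i/\lceil i/2\rceil$ decrease. Therefore
\[
\sum_{i\leq k}\ell_i\geq(n^2-1)\frac{\lfloor(k+1)^2/4\rfloor}{\lfloor n^2/4\rfloor}\geq k(k+2)-\eta k,\qquad\eta=\frac{n+1}{n^2}<1 .
\]
By lemma \ref{major}, any $k$ excesses add up to at least $k(k+1)/2-\eta k\geq0$.

Suppose first that all blocks of $M$ have the same size $a$. If $a=1$, then $j=0$. Otherwise $j\geq a$ and $\eta\leq1/2$, so $\nu_M=ja/2\leq j(j+1)/2-\eta j$. In both cases \eqref{crit} holds.

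Suppose now that the blocks have different sizes. The product of the eigenvalues of one given multiplicity is then a non-trivial character of $T_M$. Its value at $t$ is an $S$-unit of $F_0$ of height $q^{O(1)}$, so it takes $O(q^\epsilon)$ values. Fixing it gives a set of codimension $j+1$. Any $j+1$ excesses add up to at least $j(j+1)/2\geq\nu_M$, and lemma \ref{sz} applies.

\subsection{Types $C_n$ and $B_n$}

In types $B$, $C$ and $D$ we use the standard coordinates $\lambda_1,\dots,\lambda_n$. Let $p_i$ be the $i$-th elementary symmetric function of the numbers $y_k=\lambda_k+\lambda_k^{-1}-2$. It vanishes to order $2i$ at $1$. Write $H_v=(h_{1,v},\dots,h_{n,v})$, and put
\[
h_i=\sum_v|h_{i,v}|/\log q,\qquad s_i=h_1+\dots+h_i.
\]
Then the $s_i$ increase and the $s_i/i$ decrease. In types $B_n$ and $C_n$ we have $d=n(2n+1)$ and $\nu_M\leq j^2$. By lemma \ref{major} with $\kappa=1$, it suffices to find a system of orders $2,4,\dots,2n$ whose sizes increase and satisfy $\sum_{i\leq k}\ell_i\geq k(2k+1)$.

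In type $C_n$ take $b_i=p_i$ and $\ell_i=s_i$. Then
\[
s_1+\dots+s_k\geq\frac{k(k+1)}{n(n+1)}\,d\geq k(2k+1).
\]

In type $B_n$ use $p_1,\dots,p_{n-1}$ and the spin character $\chi=\prod(\lambda_k^{1/2}+\lambda_k^{-1/2})$. Their sizes are $s_1,\dots,s_{n-1}$ and $s_n/2$. We have
\begin{equation}\label{spin}
\chi^2=\sum_{i=0}^n4^{n-i}p_i,\qquad\chi(1)\neq0 .
\end{equation}
Thus $\chi$ is a polynomial in $p_1,\dots,p_{l-1}$ up to order $2l$, and $p_i$ is a polynomial in $\chi,p_1,\dots,p_{i-1}$ up to order $2i+2$. Wherever $\chi$ is inserted among the $p_i$, we get a triangular system of orders $2,4,\dots,2n$. We insert it so that the sizes increase, and conclude by the next lemma.

\begin{lemma}\label{typeB}
Let $h_1\geq\dots\geq h_n\geq0$, and let $\Sigma$ be the sum of $s_1,\dots,s_{n-1},s_n/2$. Any $k$ of these $n$ numbers add up to at least $\frac{k(2k+1)}{n(2n+1)}\Sigma$.
\end{lemma}

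\begin{proof}
We may assume $k<n$. First, $s_1+\dots+s_k\geq k(k+1)n^{-2}\,\Sigma$, which is enough. It remains to consider $\Sigma_1=s_1+\dots+s_{k-1}+s_n/2$. Put $\Sigma_2=s_k+\dots+s_{n-1}$. The two monotonicity properties give
\[
\Sigma_1\geq\frac{\Sigma_2}{n-k}\Big(\frac{k(k-1)}{n+k-1}+\frac12\Big).
\]
We need the same inequality with $k(2k+1)/(2n+2k+1)$ inside the bracket. The first bracket exceeds this by
\[
\frac{(n-k-1)(2n+1)+2k^2}{2(n+k-1)(2n+2k+1)}>0 .\qedhere
\]
\end{proof}

\subsection{Type $D_n$}

Let $n\geq4$, and exclude triality forms for the moment. Let $\chi_\pm$ be the half-spin characters, and put
\[
\chi=\chi_++\chi_-,\qquad\Pi=\chi_+-\chi_-=\prod(\lambda_k^{1/2}-\lambda_k^{-1/2}).
\]
Then \eqref{spin} holds. The $p_i$, the function $\chi$, and a constant multiple of $\Pi$ are defined over $F$. We have $d=s_1+\dots+s_{n-1}=n(2n-1)$.

Suppose first that $M$ has a factor $D_{n_0}$ with $n_0\geq2$, acting on the last $n_0$ coordinates. Put $n_1=n-n_0$. Then $t$ defines a rational class of the split simply connected group of type $B_{n_1}$. Its type $M'$ satisfies $\nu_{M'}=\nu_M-n_0(n_0-1)$, and it is bounded by the first $n_1$ coordinates of the $H_v$. The sum of the corresponding sizes is
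\[
\sum_{i\leq n_1}(n_1-i+\tfrac12)h_i\leq\frac{n_1-1/2}{n-1}\,d\leq2nn_1 .
\]
By the result for type $B$ and the remark after \eqref{crit}, the number of classes is $O(q^e)$, where
\[
e=n_1^2-\nu_{M'}+2nn_1-n_1(2n_1+1)=\nu-\nu_M .
\]

Suppose now that $M$ has no such factor. Then $\nu_M\leq j(j+1)/2$, and $\Pi$ is not constant on $T_M$. Take $\Pi$ as the first coordinate. It has order $n$ and size $s_n/2$, and
\[
n\leq\frac d{2(n-1)}\leq\frac{s_n}2\leq\frac d{n-1}.
\]
When $\Pi$ is given, $\chi=2\chi_\pm\mp\Pi$ has size $(s_{n-1}-h_n)/2$, because at each place we can use the smaller of the two half-spin characters. We follow $\Pi$ by $p_1,\dots,p_{n-2}$ and $\chi$, arranged by increasing size. By \eqref{spin} these have orders $2,4,\dots,2n-2$.

Their sizes are the numbers of lemma \ref{typeB} for the vector $(h_1,\dots,h_{n-2},h_{n-1}-h_n)$, and they add up to at least $d(n-2)/(n-1)$. So the $k$ smallest add up to at least $k(2k+1)-\eta k$, where $\eta=(2n-1)/(n-1)^2<1$. By lemma \ref{major}, any $k$ of these $n-1$ excesses add up to at least $k^2-\eta k\geq0$. We apply lemma \ref{sz} on each level set of $\Pi$, in which the image of $T_M$ still has codimension $j$. This proves the proposition if $j=0$ or $j\geq3$.

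Let $j=1$ or $2$, so that $\nu_M\leq3$. We can take the last coordinate to be $p_{n-2}$. Since $s_1+s_{n-1}\leq2s_{n-2}$, we have $s_{n-2}\geq d/(n-1)>2n+1$, and its excess is greater than $3$. When the other coordinates are given, the values of $P(y)=\prod(y-y_k)$ at $0$ and $-4$ are fixed, so $P$ moves in a pencil $P_0+\tau y(y+4)$. The general member of this pencil has simple roots, whereas $P$ has a multiple root at every singular class. The last assertion of lemma \ref{sz} therefore applies, and gives the result.

Finally let $G$ be a triality form. The three Levi subgroups of type $A_3$ are permuted transitively by Galois, so none is the type of a rational class. Hence $\nu_M\leq3$. We have $28/3\leq x_2\leq56/5$. The value $\chi_1(t)$ lies in a cubic extension of $F$, and its conjugates are $\chi_3(t)$ and $\chi_4(t)$. The differences of these three characters vanish to order $4$ at $1$, and each differs from $8$ by a function that vanishes to order $2$. So $\chi_1(t)$ lies in $O(q^2)$ classes modulo $\q^4$, and it takes $O(q^{28-x_2-12})$ values in each. By \eqref{spin}, $\chi_2(t)$ is then determined modulo $\q^6$ and takes $O(q^{x_2-6})$ values. This gives $O(q^{12})$ classes in all. For singular classes the pencil argument leaves $O(1)$ values of $\chi_2(t)$, which gives $O(q^{18-x_2})=O(q^9)$ classes, as required.

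\subsection{Exceptional types}\label{exceptional}

Put $a_i=\chi_i-\chi_i(1)$, and let $\m\subset\overline F[\cc]$ be the ideal they generate. Let $\m_l$ be the ideal of functions that vanish to order $l$ at $1\in T$, or equivalently at $1\in G$. Put $U_l=\m/(\m^2+\m_l)$. If $d_1<\dots<d_r$ are the degrees of $W$, then $\dim U_l=\#\{i:d_i<l\}$.

Let $b_1,\dots,b_r$ be a basis of the span of the $a_i$, and suppose that $b_1,\dots,b_k$ span $U_{d_{k+1}}$ for every $k<r$. By Nakayama's lemma, these $k$ functions generate the algebra $\overline F[\cc]/\m_{d_{k+1}}$. So the system has orders $d_1,\dots,d_r$.

To find such a basis, colour the Dynkin diagram with two colours so that adjacent nodes have different colours. Let $E_\pm$ be the sum of the simple root vectors of one colour, and $h_\pm$ the sum of the corresponding coroots. Put
\[
n_i=\max_{w\in W}\langle w\omega_i,h_+\rangle+\max_{w\in W}\langle w\omega_i,h_-\rangle .
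\]

\begin{lemma}\label{zero}
The $a_i$ with $n_i\leq l-2$ are linearly independent in $U_l$.
\end{lemma}

\begin{proof}
Let $b$ be a linear combination of these $a_i$ that lies in $\m^2+\m_l$. Put $u(z)=\exp(zE_+)\exp(zE_-)$. For $Y\in\g$, the derivative of $b(u(z)e^{\tau Y})$ at $\tau=0$ is a polynomial in $z$. Each pair $(E_\pm,h_\pm)$ belongs to an $\mathfrak{sl}_2$-triple, so its degree is at most $l-2$. Since $u(z)$ is unipotent, $\m^2$ does not contribute to the derivative, and so the polynomial vanishes to order $l-1$ at $0$. It is therefore zero. Thus $db$ vanishes at the regular unipotent element $u(1)$. But the $d\chi_i$ are independent at a regular element \cite[Theorem 8.1]{St1}, so $b=0$.
\end{proof}

The dominant conjugates of $h_\pm$ are both $\varpi_2^\vee$ in $F_4$, both $\varpi_4^\vee$ in $E_6$, and both $\varpi_2^\vee$ in $E_8$. In $E_7$ they are $\varpi_3^\vee$ and $\varpi_2^\vee+\varpi_7^\vee$. The $n_i$ can now be read from the inverse Cartan matrix, and so can the lower bounds
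\[
x_i\geq d\,\min_k\langle\omega_i,\varpi_k^\vee\rangle/\langle\rho,\varpi_k^\vee\rangle .
\]
In type $E_6$ we may replace $\omega_i$ by $(\omega_i-w_0\omega_i)/2$ in this formula, because the $H_v$ are symmetric. The results are as follows.
\[
\begin{array}{c|l|l|l}
&\text{nodes}&\text{degrees }d_k&n_i\\ \hline
G_2&1,2&2,6&\\
F_4&4,1,3,2&2,6,8,12&4,6,8,12\\
E_6&[1,6],2,[3,5],4&2,5,6,8,9,12&4,4,6,8,8,12\\
E_7&7,1,[2,6],3,5,4&2,6,8,10,12,14,18&5,6,9,9,12,13,17\\
E_8&8,1,7,2,6,3,5,4&2,8,12,14,18,20,24,30&6,10,12,16,18,20,24,30
\end{array}
\]
\[
\begin{array}{c|l}
&\text{lower bounds for the }x_i\text{, in the same order}\\ \hline
G_2&4.6,\ 8.4\\
F_4&6.5,\ 9.4,\ 13,\ 18.9\\
E_6&7,\ 7,\ 9.7,\ 14.1,\ 14.1,\ 19.5\\
E_7&7.8,\ 9.8,\ 14.7,\ 15.6,\ 19.7,\ 23.4,\ 29.5\\
E_8&10.7,\ 17.1,\ 21.5,\ 25.6,\ 32.3,\ 34.2,\ 42.7,\ 51.3
\end{array}
\]

We take the $a_i$ in the order shown. In type $E_6$ we replace each bracketed pair by its sum and a constant multiple of its difference. These are defined over $F$ and have the same size as before.

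The first $k$ functions span $U_{d_{k+1}}$ for the following reasons. For $k=1$, a non-trivial character has a non-zero quadratic term at $1$. If $k\geq2$ is not the first position of a bracket, the table shows that lemma \ref{zero} applies. At the first position of a bracket, one of the two orders of the bracket then works.

We obtain a triangular system with orders $d_k$ and positive excesses. For either order of the brackets, any $j$ excesses add up to at least the number $\sigma_j$ below.
\begin{equation}\label{sigma}
\begin{array}{c|l|l}
&\sigma_1,\dots,\sigma_{r-1}&\text{largest }\nu_M\text{ in rank }1,\dots,r-1\\ \hline
G_2&2&1\\
F_4&3,7,12&1,4,9\\
E_6&2,5,10,15,21&1,3,6,12,20\\
E_7&3,8,14,21,29,39&1,3,6,12,20,36\\
E_8&8,17,27,38,53,67,86&1,3,6,12,20,36,63
\end{array}
\end{equation}
Hence there are $O(q^{\nu-\sigma_j})$ classes of type $M$. This completes the proof of proposition \ref{classes}.

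\section{\textbf{Proof of the main theorems}}

\subsection{The Hilbert--Schmidt bound}

Let $\cR$ be the right regular representation on $L^2(\Gamma(\q)\backslash G_S)$. Let $\Lambda_\theta$ be multiplication by the characteristic function of the preimage of $\cX_\theta$.

\begin{proposition}\label{HS}
Let $a\in A^-$ satisfy $\|a\|^2\ll q^d$, and let $\phi$ be the characteristic function of $UaU$. Then
\[
\|\Lambda_\theta\cR(\phi)\|_\HS^2\ll_\theta q^{d+\epsilon}\|a\|^2 .
\]
\end{proposition}

\begin{proof}
Put $\check\phi(g)=\phi(g^{-1})$. Since $\Gamma(\q)$ is normal in $\Gamma(1)$, the left side equals
\[
V(\q)\int_{\cX_\theta}\sum_{\gamma\in\Gamma(\q)}(\phi*\check\phi)(x^{-1}\gamma x)\,dx .
\]
The function $\phi*\check\phi$ is a spherical matrix coefficient of $L^2(G_S)$. By \cite[Theorem 2]{CHH} and \eqref{cartan}, its value at $g$ is at most $\|\phi\|_2^2\,\Xi(g)\ll\|a\|^2\|g\|^{-1+\epsilon}$. On its support we have $\|g\|_{\lambda,v}\ll e^{\langle\lambda,H_v\rangle}$, where $H_v=H_v(a)-w_0H_v(a)$. By \eqref{eig}, only classes that lie above the set $\cC$ of section \ref{triangular} contribute, and there are boundedly many above each point. After a dyadic subdivision of the numbers $\|g\|_v$, it suffices to show that
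\[
\sum_{\cO\text{ above }\cC}J(\cO)\ll Rq^\epsilon .
\]

Fix the type $M$. Then $m\geq\nu-\nu_M$, so the classes of case (I) are covered by propositions \ref{oneclass} and \ref{classes}. If $M=G$ there are boundedly many classes, and $\Nm\mathfrak b\ll q$. This covers case (III) and the unipotent classes of case (II).

There remain the classes of case (II) for which $(G,M)$ has one of the types
\[
(E_7,E_6),\qquad(E_8,E_6),\qquad(E_8,E_6+A_1),\qquad(E_8,E_7).
\]
The smallest unipotent classes of $E_6$ and $E_7$ with component group $S_3$ have dimensions $58$ and $94$. Hence $\nu-m$ is at most $7$, $7$, $8$, $16$ respectively.

Here $t\neq1$ lies in the connected centre of a Levi subgroup of type $E_6$, and $\q$ divides $D$. Thus $\Nm\mathfrak b\ll\prod_{v\in S}|D|_v$. In $E_7$, the roots restrict to this centre as one pair $\pm\alpha$ of multiplicity $27$. Since $\sum_v\langle2\rho,H_v(t)\rangle\leq2d\log q+O(1)$, we get $\Nm\mathfrak b\ll q^{266/27}\leq q^{10}$. In $E_8$ they restrict to a system of type $G_2$ whose short roots have multiplicity $27$. On any vector, the sum of the absolute values of the long roots is at most twice that of the short roots. So $\Nm\mathfrak b\ll q^{3\cdot496/27}\leq q^{56}$.

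By \eqref{sigma}, the number of classes is $O(q^{\nu-\sigma})$ with $\sigma=39$, $67$, $86$, $86$ respectively. In each case $q^{\nu-\sigma-m}\,\Nm\mathfrak b\ll1$, and proposition \ref{oneclass} gives the result.
\end{proof}

\begin{proof}[Proof of theorem \ref{count}]
The ball is covered by $O(R^\epsilon)$ sets $UaU$ with $a\in A^-$ and $\|a\|\ll R$. After enlarging $U$ we may assume that $a=a_1^2a_2$, with $a_i\in A^-$ and $\|a_1\|^2\asymp\min(\|a\|,q^d)$. Let $\phi_i$ be the characteristic function of $U'a_iU'$. For a sufficiently large $U'$ we have $\phi_1*\phi_2*\phi_1\gg1$ on $U^2aU^2$. Integrating its kernel along the diagonal gives
\[
V(\q)\,\#(\Gamma(\q)\cap UaU)\ll\|\Lambda_1\cR(\phi_1)\|_\HS\,\|\phi_2\|_1\,\|\Lambda_1\cR(\check\phi_1)\|_\HS .
\]
By proposition \ref{HS} the right side is $\ll q^{d+\epsilon}\|a_1\|^2\|a_2\|^2$. Finally $\|a_1\|^2\|a_2\|^2\asymp\max(\|a\|,\|a\|^2q^{-d})$.
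\end{proof}

\subsection{A lower bound for eigenvalues}

Choose elements $a_1,\dots,a_l$, one on each extreme ray of each cone $A_v^-$.

\begin{lemma}\label{lower}
Let $\Omega$ be bounded. There are $a_0\in A^-$ and a non-negative $e\in C_c^\infty(G_S)$ with the following property. Put $h_{j,n}=e*\delta_{a_0a_j^n}*e$, where $\delta_a$ is the point mass at $a$. For every $\pi\in\Omega$ there is an index $j$ such that $\pi(h_{j,n})$ has an eigenvalue $\zeta$ with
\[
|\zeta|\gg_\Omega\|a_j^n\|^{-2/p(\pi)} .
\]
This holds for $n=0$ in all cases, and for all $n\geq0$ if $p(\pi)>2$.
\end{lemma}

\begin{proof}
We have $p(\pi)=\max_vp(\pi_v)$, so we can work at one place. The operators are compact, so it suffices to bound their spectral radii. We write $P_v=M_vN_v$.

Let $v$ be finite. Choose an open compact subgroup with an Iwahori factorization, so small that each $\pi_v$ has a non-zero vector fixed by all its $U$-conjugates. Let $e$ be its idempotent, and take $a_0=1$. The operators $\pi(e)\pi(a)\pi(e)$ are multiplicative in $a\in A_v^-$. Suppose that $p=p(\pi_v)>2$. If the spectral radius at every $a_j$ were less than $\delta_{P_v}(a_j)^{1/p}$, then \eqref{cartan} would put a non-zero matrix coefficient in $L^{p'}$ with $p'<p$. This is impossible, and the lemma follows.

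Let $v$ be archimedean. An irreducible quotient $\sigma$ of the Jacquet module of $\pi_v$ gives a non-zero continuous map $\ell$ from the smooth vectors to $\sigma$, with $\ell\circ\pi(nm)=\sigma(m)\circ\ell$ \cite{W}. Such quotients exist, and $\|d\sigma\|$ is bounded in terms of $\Omega$. Let $\chi$ be the character by which the split torus acts on $\sigma$. If $p=p(\pi_v)>2$, we can choose $\sigma$ and $j$ so that $|\chi(a_j)|\geq\delta_{P_v}(a_j)^{1/p}$, by \cite{CM}. Let $e$ have integral $1$. It suffices to show that $\mathsf T=\pi(e*e)\pi(a)$ has spectral radius at least $|\chi(a)|/2$ for all $a\in a_0A_v^-$. We use an invariant cone, as in Perron--Frobenius theory.

For a smooth vector $\mathbf v$ put $\phi_{\mathbf v}(x)=\ell(\pi(x)\mathbf v)$, where $x$ lies in the ball of radius $\eta$ in the opposite unipotent group $\overline N_v$. Write $g=n(g)m(g)\bar n(g)$ near $1$. Then
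\[
\phi_{\mathsf T\mathbf v}(x)=\chi(a)\int(e*e)(g)\,\sigma(m(xg))\,\phi_{\mathbf v}(a^{-1}\bar n(xg)a)\,dg .
\]
For $x$ and $g$ near $1$, the map $x\mapsto\sigma(m(xg))$ has Lipschitz constant at most $L/4$, where $L$ depends only on $\Omega$. Take $\eta\leq1/(8L)$ and the support of $e$ so small that $\|\sigma(m(xg))-1\|\leq1/8$. Take $a_0$ so regular that $x\mapsto a^{-1}\bar n(xg)a$ maps the ball into itself with Lipschitz constant at most $1/8$.

Suppose that $\mathrm{Lip}(\phi_{\mathbf v})\leq L|\phi_{\mathbf v}(1)|$. The formula gives
\[
|\phi_{\mathsf T\mathbf v}(1)|\geq\tfrac12|\chi(a)|\,|\phi_{\mathbf v}(1)|,\qquad\mathrm{Lip}(\phi_{\mathsf T\mathbf v})\leq\big(\tfrac9{32}+\tfrac9{64}\big)L\,|\chi(a)|\,|\phi_{\mathbf v}(1)| .
\]
So $\mathsf T\mathbf v$ satisfies the same hypothesis. If $\ell(\mathbf v_0)\neq0$, the hypothesis holds for $\mathbf v=\pi(a_0^k)\mathbf v_0$ with $k$ large. Hence $|\ell(\mathsf T^n\mathbf v)|\geq(|\chi(a)|/2)^n|\ell(\mathbf v)|$ for all $n$. Since $\ell\circ\pi(e*e)$ is bounded on the Hilbert space, the bound for the spectral radius follows.
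\end{proof}

\subsection{Mass in the cusps}

\begin{lemma}\label{mass}
Let $\varphi\in L^2(\Gamma(\q)\backslash G_S)$ satisfy $\cR(h_{j,n})\varphi=\zeta\varphi$ with $|\zeta|\gg q^{-d}$. Suppose that $\varphi$ is cuspidal, or that it has an infinitesimal character in a given finite set. If $\theta$ is sufficiently large, then $\|\Lambda_\theta\varphi\|^2\geq\frac12\|\varphi\|^2$.
\end{lemma}

\begin{proof}
We may assume that $G$ is isotropic. Regard $\varphi$ as a function of norm $1$ on $G(F)\backslash G(\A)$. Write the points of a Siegel set as $pe^Hk$. Here $p$ lies in a compact subset of a minimal parabolic subgroup $P_0(\A)$, $k$ lies in a maximal compact subgroup, and the simple relative roots $\alpha$ are bounded below on $H$. Put $|H|=\sum_\alpha|\alpha(H)|$. Let $\mathsf m(H)$ be the $L^2$-norm of $\varphi$ on the set of $pe^{H'}k$ with $|H'-H|\leq1$, so that $\mathsf m(H)\ll1$. It suffices to show that $\mathsf m(H)\ll e^{-c|H|}$ for $|H|\geq C\log q$, with $c>0$.

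Let $P$ be the maximal parabolic subgroup attached to $\alpha$, and $\varphi_P$ the constant term. We have $\varphi=\cR(e)\varphi'$ with $\|\varphi'\|\ll q^d$. So every derivative of $\varphi$ is $O(q^Ce^{C|H|})$, with $C$ independent of the derivative. The usual integration by parts \cite[I.2.10]{MW} gives, for every $i\geq0$,
\[
|(\varphi-\varphi_P)(pe^Hk)|\ll_i(q^Ce^{-\alpha(H)})^i\,q^Ce^{C|H|}.
\]
The level enters that argument only through the lattices of frequencies, whose non-zero vectors have length $\gg q^{-C}$. Hence $|\varphi-\varphi_P|\ll e^{-|H|}$ when $\alpha(H)\geq|H|/(3r)$ and $|H|\geq C\log q$.

Given a large $H$, choose $\alpha$ with $t=\alpha(H)\geq|H|/r$. If $\varphi$ is cuspidal, then $\varphi_P=0$ and we are done. Otherwise let $\varpi$ be the coweight dual to $\alpha$, and $\rho_0$ the half sum of the roots of $P_0$. For each $g$, the function
\[
u(\tau)=e^{-\tau\rho_0(\varpi)}\varphi_P(e^{\tau\varpi}g)
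\]
is an exponential polynomial of bounded degree. Its exponents lie in a finite set determined by the infinitesimal character. Since $\varphi$ is square-integrable, only exponents with negative real part occur \cite[I.4.11]{MW}. Hence there is a $c>0$, independent of $\q$, such that $|u(\tau)|^2\ll e^{-c\tau}\int_0^1|u|^2$ for $\tau\geq0$.

We apply this starting from $H-\frac t2\varpi$. Along the segment from that point to $H$, the function $\varphi_P$ approximates $\varphi$ as above. Integrating in the other variables gives $\mathsf m(H)^2\ll e^{-ct/2}+e^{-|H|}$.
\end{proof}

\subsection{Completion of the proof}

\begin{proof}[Proof of theorem \ref{density}]
Suppose that $p>2$. It suffices to count the representations for which lemma \ref{lower} gives one index $j$. Choose $n$ with $\|a_j^n\|^2\asymp q^d$, and put $a=a_0a_j^n$ and $h=h_{j,n}$. We may assume that $e$ is supported in $U$. Then $h$ is supported in $UaU$, and
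\[
0\leq h\ll\vol(U^2\cap aU^2a^{-1})\ll\vol(UaU)^{-1}\ll\|a\|^{-2}.
\]
The kernels are non-negative, so proposition \ref{HS} gives
\[
\|\Lambda_\theta\cR(h)\|_\HS^2\ll q^{d+\epsilon}\|a\|^{-2}\ll q^\epsilon .
\]

Decompose the subspace to be counted into an orthogonal sum of irreducible representations. By lemma \ref{lower}, each summand contains a unit eigenvector $\varphi_i$ of $\cR(h)$ with eigenvalue $|\zeta_i|\gg q^{-d/p}$. These vectors are orthonormal. By lemma \ref{mass}, for a suitable fixed $\theta$,
\[
\frac12\sum_i|\zeta_i|^2\leq\sum_i\|\Lambda_\theta\cR(h)\varphi_i\|^2\leq\|\Lambda_\theta\cR(h)\|_\HS^2 .
\]
So there are $O(q^{2d/p+\epsilon})$ summands. For $p=2$ the same argument with $n=0$ gives $O(q^{d+\epsilon})$. Since $V(\q)\asymp q^d$, this proves theorem \ref{density}, and with it theorem \ref{mult}.
\end{proof}

\end{document}
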